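\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Coexistence in the Multitype Contact Process]{Coexistence and the Failure of the Ratio Rule in the Multitype Contact Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 92D25.}
\keywords{Multitype contact process, competitive exclusion, coexistence, fluid limit, Lotka-Volterra equations, replicator equations.}

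\begin{abstract}
In the multitype contact process, two species compete for the sites of $\Z^d$. Neuhauser conjectured in 1992 that the species with the larger ratio of birth rate to death rate drives the other one out. We disprove this for the nearest-neighbor model in every dimension. First, we derive a fluid limit, which is a replicator equation with diffusion, and deduce that in high dimensions the species coexist on an open set of parameters. Next, we show that for $d\ge2$ a much longer-lived species can take over although its ratio is smaller, and that in all dimensions the conjecture is correct up to a bounded error in the ratios. Finally, on $\Z$ we find the asymptotics of the phase boundary. There the conjecture fails for every pair of unequal death rates, in favor of the shorter-lived species.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
Let $\cN\subset\Z^d\setminus\{0\}$ be a finite symmetric set that generates $\Z^d$. Write $x\sim y$ if $y-x\in\cN$, and put $D=|\cN|$ and $m=D-1$. The nearest-neighbor model has $\cN=\{\pm e_1,\dots,\pm e_d\}$. A site is either vacant (state $0$) or holds one individual of type $1$ or $2$. If $x$ has $n_i(x)$ neighbors of type $i$, its transitions are
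\[
0\to i\ \text{ at rate }\beta_in_i(x),\qquad i\to0\ \text{ at rate }\delta_i,\qquad i=1,2,
\]
where all four parameters are positive. This is the multitype contact process $\xi_t$ of Neuhauser \cite{N}. We set $\lambda_i=\beta_i/\delta_i$.

The process is constructed from Poisson birth arrows and death marks for each type. Each arrow and each mark preserves the order $2<0<1$. Hence $\xi_t$ is stochastically increasing in $\xi_0$ and $\beta_1$, and decreasing in $\beta_2$. We refer to this as monotonicity.

\subsection{Exclusion and coexistence}

\begin{definition}
Type $1$ wins if the following holds for every translation invariant initial law under which type $1$ is a.s.\ present: each site is a.s.\ free of type $2$ at all large times, and $\liminf_{t\to\infty}\PP(\xi_t(0)=1)>0$. The definition for type $2$ is symmetric.
\end{definition}

\begin{definition}
The types coexist if there is a translation invariant stationary law under which there are a.s.\ infinitely many individuals of each type.
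\end{definition}

In a well-mixed population the densities solve the Lotka-Volterra equations $\dot u_i=u_i(D\beta_i(1-u_1-u_2)-\delta_i)$. Then $\beta_1^{-1}\log u_1-\beta_2^{-1}\log u_2$ has the constant derivative $\lambda_2^{-1}-\lambda_1^{-1}$, and the type with the smaller ratio disappears. Neuhauser \cite{N} conjectured that the same happens on the lattice: if $\lambda_1>\lambda_2$, then type $2$ dies out from every translation invariant initial law in which type $1$ is present. We call this the \emph{ratio rule}. It is one of the open problems in Durrett's Wald lectures \cite{D09}. It would confine coexistence to the surface $\lambda_1=\lambda_2$, in agreement with the principle of competitive exclusion for a single resource.

\subsection{Previous results}
Neuhauser proved the ratio rule for $\delta_1=\delta_2$. She also showed that two supercritical types with identical rates cluster for $d\le2$ and coexist for $d\ge3$. The exclusion theorem for equal death rates was strengthened by Durrett and Neuhauser \cite{DN97} and by Mountford, Barrios Pantoja and Valesin \cite{MPV}. Coexistence of unequal competitors has been obtained by adding a mechanism to the model, such as fires together with different dispersal ranges \cite{CD}, or seasons \cite{CDL}.

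For unequal death rates and equal ratios, demographic noise favors the longer-lived type in finite well-mixed populations \cite{LKD}. De Oliveira and Dickman \cite{OD} observed such an advantage in lattice simulations too. We know of no earlier rigorous counterexample to the ratio rule, and of no coexistence result for the unmodified process with $\lambda_1\ne\lambda_2$.

\subsection{Overview of results}
Our approach has a parallel in the method of G\"un and Yilmaz \cite{GY} for a model of pair formation. They pass to a fluid limit and remove a normalizing denominator by a time change, which leaves Lotka-Volterra and replicator equations. A similar denominator appears here when births are fast, because each vacancy is filled by the winner of a race between Poisson clocks. The well-mixed density of type $1$ then solves
\begin{equation}\label{rep}
\dot u=\frac{(\beta_1\delta_2-\beta_2\delta_1)\,u(1-u)}{\beta_1u+\beta_2(1-u)},
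\end{equation}
a time-changed replicator equation. On the lattice the denominator varies from site to site, so no time change removes it. However, it is the increment of a weighted count of edges, and it cancels in the drift of that count. In Section \ref{sec2} we use this to find the first correction to \eqref{rep}, which comes from pairs of adjacent vacancies.

In Section \ref{sec3} we take $d\ge3$, equal large ratios and nearly equal death rates. Theorem \ref{fluid} gives the fluid limit
\begin{equation}\label{pde}
\partial_tu=\mathcal Du+Q\,u(1-u)(1-2u),\qquad \mathcal D=\frac1{2D}\sum_{e\in\cN}(e\cdot\nabla)^2,
\end{equation}
where $Q$ is defined by three coalescing random walks. If $Q>0$, each type grows when it is rare. We deduce in Theorem \ref{coex} that the types coexist on a nonempty open set of parameters, for the nearest-neighbor model in high dimensions and for suitable $\cN$ in every $d\ge3$.

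Section \ref{sec4} is about exclusion. By Theorem \ref{excl}, type $1$ wins if $\lambda_1\ge\lambda_2+C$, where $C$ depends only on $\cN$ and the death rates. This error cannot be removed. If $d\ge2$ and $\delta_1/\delta_2$ is large, then for large $\lambda_2$ it is type $2$ that wins whenever $\lambda_1\le\lambda_2+c\,\delta_1/\delta_2$.

In Section \ref{sec5} we treat the nearest-neighbor model on $\Z$. Theorem \ref{oned} locates its phase boundary at $\lambda_1=\lambda_2-(K+o(1))\lambda_2^{-3}$ as $\lambda_2\to\infty$, where
\begin{equation}\label{K}
K=\frac{(z_2-z_1)(13-8z_1-8z_2)}{192},\qquad z_1=\frac{\delta_2}{3\delta_1+\delta_2},\quad z_2=\frac{\delta_1}{\delta_1+3\delta_2}.
\end{equation}
Since $z_1+z_2\le1$, the constant $K$ has the sign of $\delta_1-\delta_2$.

\subsection{Some remarks and open problems}
The limit of fast births is a death-birth updating rule of the kind used in \cite{OHLN}. The passage from a reaction-diffusion limit to coexistence is due to Durrett and Neuhauser \cite{DN94}. Cox, Durrett and Perkins \cite{CDP} developed it for perturbations of the voter model. Their theorems do not apply here, because our reaction term is of much smaller order than the perturbation. We use perturbed test functions \cite{Ku} and one-block and two-block estimates in the spirit of \cite{GPV}. Deducing fixation from a bounded density with a drift, as we do in Lemma \ref{crit}, is familiar from \cite{NNS}.

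We do not determine the sign of $Q$ for the nearest-neighbor model in low dimensions. We also leave open whether coexistence can occur for $d\le2$, and whether the ratio rule fails for all unequal death rates when $d\ge2$.

\section{Reduction to a two-state dynamics}\label{sec2}

From now on $\eps=1/\lambda_2$ is small and $\lambda_1=\lambda_2+b$. Constants may depend on $\cN$ and on bounds for $\delta_i^{\pm1}$ and $|b|$, but not on $\eps$. Unless stated otherwise, the process starts without vacancies.

\subsection{Labels and vacancies}
Let $\omega_x$ be the indicator that $x$ is vacant. The \emph{label} $\zeta_x$ is $1$ if the current or most recent occupant of $x$ has type $1$, and $0$ otherwise. The pair $(\zeta,\omega)$ is Markov, with generator $\cL$. For finite $W\subset\Z^d$, let $\chi_W$ be the indicator that the labels in $W$ are not all equal. For a translation invariant initial law, put
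\[
i(t)=\sum_{y\sim0}\PP(\zeta_0(t)\ne\zeta_y(t)),\qquad I(T)=\int_0^Ti(t)\,dt.
\]

\begin{lemma}\label{vac}
Let $A$ be a set of $k$ sites.
\begin{itemize}
\item[(a)] $\PP(A\text{ is vacant at time }t)\le C_k\eps^k$ for all $t$. This remains true if some sites are frozen in an occupied state.
\item[(b)] If the initial law is translation invariant, then
\[
\int_0^T\EE\Big[\chi_W(t)\prod_{x\in A}\omega_x(t)\Big]dt\le c_{k,W}(\eps)\,(I(T)+i(0)),
\]
where $c_{k,W}(\eps)\le C_{k,W}\eps^{k-1/2}$, and $c_{k,W}(\eps)\to0$ as $k\to\infty$ for fixed $\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
Use a graphical representation with arrows common to both types at rate $\min\beta_i$ and potential death marks at rate $\max\delta_i$. Keep the common arrows in one direction $e\in\cN$. The occupied set contains the resulting one-sided contact process. If $A$ is vacant at time $t$, the dual of that process started from $A\times\{t\}$ has a lifetime $\tau\le t$. We have
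\begin{equation}\label{tau}
\PP((j-1)\eps<\tau\le j\eps)\le\min\big\{(1-e^{-C\eps j})^k,\ Ce^{-cj}\big\}.
\end{equation}
The first bound holds because each site of $A$ needs a death mark. For the second, cut time into blocks whose length is a large multiple of $\eps$. The dual then dominates a $1$-dependent oriented percolation of density close to one. Its cluster is infinite with positive probability, and the height of a finite cluster has an exponential tail \cite{D84}. When a cluster dies, restart from a surviving site of the dual. The number of restarts is dominated by a geometric variable, which proves \eqref{tau}.

Let $v_k$ be the supremum of the probabilities in (a). Summing \eqref{tau} gives $v_k\le C_k\eps^{k-1/2}$. The event that $A$ is vacant is entered at mean rate at most $Ckv_{k-1}$. It is left at rate at least $c/\eps$ unless a given outside neighbor of $A$ is vacant. Thus $v_k\le C_k\eps v_{k-1}+v_{k+1}$, and (a) follows by induction.

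For (b) we may take $W$ connected. Let $U_j$ be the set reached from $W$ by following all arrows backward from time $t$ to time $(t-j\eps)_+$, ignoring deaths. It is connected. Since arrows have rate $O(1/\eps)$, the size $|U_j|$ is $O(j^d)$ in every $L^r$. If $\chi_W(t)=1$, some edge of $U_j$ has unequal labels at the earlier time. The state at that time is independent of the later marks, so the integrand in (b) is at most
\[
\sum_{j:(j-1)\eps<t}\EE\big[|U_j|;\,(j-1)\eps<\tau\le j\eps\big]\;i((t-j\eps)_+).
\]
Apply H\"older's inequality and \eqref{tau}, and integrate in $t$. The last claim follows by dominated convergence.
\end{proof}

Let $V_j$ be the indicator that $W$ contains at least $j$ vacancies. We write $f=O_k$ if, for some fixed finite $W$,
\[
|f|\le C\chi_W\sum_{j=0}^{k+1}\eps^{k-j}V_j.
\]
Then $\EE|f|=O(\eps^k)$ at all times. Let $P$ denote averaging over neighbors and $\Delta=P-\mathrm{Id}$. Put
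\[
\eta=\delta_1-\delta_2,\qquad \phi_x=\delta_2+\eta\zeta_x,\qquad B_x=P\phi_x,\qquad h_x=\frac{\phi_x}{DB_x}.
\]
Let $\cA$ generate the dynamics in which $x$ copies the label of each disagreeing neighbor at rate $\delta_1\delta_2/(DB_x)$. Thus $\cA\zeta_x=\delta_1\delta_2\Delta\zeta_x/B_x$.

\begin{lemma}\label{elim}
Let $F$ and $G$ be local functions of the labels, and assume that $G$ vanishes when all labels agree.
\begin{itemize}
\item[(a)] $\cL\big(\omega_xG/(DB_x)\big)=h_xG-\eps^{-1}\omega_xG+O_1$.
\item[(b)] There is a local function $\tilde F=F+O(\chi_WV_1)$ with $\cL\tilde F=\cA F+O_1$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), deaths contribute $h_xG(1-\omega_x)$. If $x$ is the only vacancy in a large enough window, it is filled at rate $DB_x/\eps+O(1)$. If there are more vacancies, births contribute $O(\chi_W/\eps)$. This proves (a).

For (b), let $G_x$ be the change of $F$ when $\zeta_x$ flips, multiplied by the sum of $\phi_y$ over the neighbors $y$ that disagree with $x$. Then $\cL F=\eps^{-1}\sum_x\omega_xG_x+O_1$ and $\cA F=\sum_xh_xG_x$. Take $\tilde F=F+\sum_x\omega_xG_x/(DB_x)$.
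\end{proof}

\subsection{Removing the denominator}
For $x\sim y$, let $a_{xy}$ be the average of $\zeta$ over the $m$ neighbors of $x$ other than $y$. Define
\[
s_{xy}=\frac{a_{xy}+a_{yx}}2,\quad S_{xy}=\delta_2+\eta s_{xy},\quad g_{xy}=\frac{s_{xy}-\zeta_y}{S_{xy}},\quad J_{xy}=h_xg_{xy}+h_yg_{yx}.
\]
Give the edge a weight according to the states of its endpoints:
\[
\psi_{xy}=\eps\cdot\begin{cases}
\beta_1&\text{for }\{1,1\}\text{ and }\{1,0\},\\
-\beta_2&\text{for }\{2,2\}\text{ and }\{2,0\},\\
0&\text{for }\{1,2\},\\
\big(\beta_1\delta_1s_{xy}-\beta_2\delta_2(1-s_{xy})\big)/S_{xy}&\text{for }\{0,0\}.
\end{cases}
\]
If $b=0$ and there are no vacancies, changing $x$ from type $2$ to type $1$ raises the total weight by $DB_x$. This is the denominator in the rates of $\cA$.

\begin{lemma}\label{edge}
There is a local function $\tilde\psi_{xy}=\psi_{xy}+O(\eps\chi_W)$ such that
\begin{equation}\label{main}
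\cL\tilde\psi_{xy}=T_{xy}+T_{yx}+\eps\delta_1\delta_2\big[b\mathbf 1_{\{\zeta_x\ne\zeta_y\}}+(\delta_1+\delta_2)J_{xy}\big]+O_2,
\end{equation}
where
\[
T_{xy}=\eps\beta_1\beta_2\,\omega_x\sum_{z\sim x}(1-\omega_y)(1-\omega_z)(\zeta_z-\zeta_y),\qquad\sum_{y\sim x}T_{xy}=0.
\]
Moreover,
\begin{equation}\label{JW}
\delta_1\delta_2DJ_{xy}=w_{xy}\cA\zeta_x+w_{yx}\cA\zeta_y,\qquad w_{xy}=\frac{DB_x+m\phi_y}{mS_{xy}}-1.
\end{equation}
\end{lemma}

\begin{proof}
We list the contributions to $\cL\psi_{xy}$. There are none in the states $\{1,1\}$ and $\{2,2\}$. In the state $\{1,2\}$, deaths contribute $\eps(\beta_1\delta_2-\beta_2\delta_1)=\eps\delta_1\delta_2b$. If $x$ is vacant and $y$ is occupied, births at $x$ contribute $T_{xy}$, and the death of $y$ contributes $\eps(\beta_1+\beta_2)\delta_1\delta_2g_{xy}$. If $x$ and $y$ are the only vacancies nearby, births contribute
\[
2m\eps(\beta_1+\beta_2)\delta_1\delta_2b\,s_{xy}(1-s_{xy})/S_{xy}=O(\chi_W).
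\]
If they are both vacant and there are further vacancies nearby, the contribution is $O(\chi_W/\eps)$. The last two cases are $O_2$.

Now $\eps(\beta_1+\beta_2)=\delta_1+\delta_2+O(\eps)$. By Lemma \ref{elim}(a), adding a term of size $\eps\chi_W$ to $\psi_{xy}$ replaces $\omega_xg_{xy}$ by $\eps h_xg_{xy}+O_2$. This proves \eqref{main}. The sum of $T_{xy}$ over $y$ vanishes by antisymmetry in $y$ and $z$.

For \eqref{JW}, put
\begin{equation}\label{ell}
\ell_x=1-Dh_x=\eta\Delta\zeta_x/B_x.
\end{equation}
We have $\eta g_{xy}=1-\phi_y/S_{xy}$ and $D(\ell_xB_x+\ell_yB_y)=m(2S_{xy}-\phi_x-\phi_y)$. Therefore
\[
\eta DJ_{xy}=(1-\ell_x)\Big(1-\frac{\phi_y}{S_{xy}}\Big)+(1-\ell_y)\Big(1-\frac{\phi_x}{S_{xy}}\Big)=w_{xy}\ell_x+w_{yx}\ell_y.
\]
Divide by $\eta$. The case $\eta=0$ follows by continuity.
\end{proof}

\section{Fluid limit and coexistence}\label{sec3}

In this section $d\ge3$, $\delta_2=1$, $\delta_1=1+\eta$ with $\eta\downarrow0$, and $b=0$.

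\subsection{Fluid limit of the label process}
Consider coalescing random walks with generator $\Delta$ and transition function $p_t$. Let $\rho(x,z)$ be the probability that the walks from $x$ and $z$ coalesce, and $\rho(x,z,z')$ the probability that all three do. Let $\Delta_x$ act on the variable $x$. Define $\alpha_1$ as the average of $\Delta_x\rho(x,z,z')$ over distinct neighbors $z,z'$ of $x$. Define $\alpha_2$ as its average over paths $z\sim x\sim y\sim z'$ with $z\ne y$ and $z'\ne x$. Put
\begin{equation}\label{Q}
Q=\frac{\alpha_2}m-\frac{(m^2+1)\alpha_1}{2m^2D}.
\end{equation}

\begin{theorem}\label{fluid}
One can choose $\eps=\eps(\eta)\to0$ so that $N=(\eps\eta^2)^{-1/2}$ is an even integer and the following holds. Fix $R$. Start from arbitrary configurations without vacancies and freeze the sites outside $(-RN,RN)^d$. Let $u^N_t$ be the measure on $(-R,R)^d$ with mass $N^{-d}\zeta_x(N^2t)$ at $x/N$. Then the processes $u^N$ are tight for the vague topology. Every limit point is a.s.\ continuous in time and has a density $u\in[0,1]$ that solves \eqref{pde} in the sense of distributions.
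\end{theorem}

The proof needs two lemmas. Let $\cA_0$ be the voter model generator, which is $\cA$ at $\eta=0$, and let $\nu_u$ be its stationary law with density $u$. By duality, the $\nu_u$-mean of $\prod_{x\in A}\zeta_x$ is $\EE u^X$, where $X$ is the final number of coalescing walks started from $A$ \cite[Chapter V]{L}. Define
\[
q_x=\frac2{mD^2}\,\Delta\zeta_x\sum_{y\sim x}s_{xy}(s_{xy}+ma_{yx}-D\zeta_y).
\]

\begin{lemma}\label{voter}
\begin{itemize}
\item[(a)] For local $f$, $\sup_\zeta|e^{T\cA_0}f(\zeta)-\nu_{p_T*\zeta(0)}(f)|\to0$ as $T\to\infty$.
\item[(b)] $\nu_u(q_x)=Qu(1-u)(1-2u)$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to prove (a) for $f=\prod_{x\in A}\zeta_x$. With probability close to one, no dual walks meet after a large fixed time. From then on we may replace them by independent walks. At time $T$, the law of each is within $o(1)$ of $p_T$ in total variation. This gives (a).

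For (b), duality gives
\begin{align*}
\nu_u(\zeta_x\zeta_z\zeta_{z'})={}&u^3+u^2(1-u)\big[\rho(x,z)+\rho(x,z')+\rho(z,z')\big]\\
&+u(1-u)(1-2u)\rho(x,z,z').
\end{align*}
Since $\rho(\cdot,z)$ is harmonic away from $z$, for $z,z'\ne x$ we get
\[
\nu_u(\zeta_z\zeta_{z'}\Delta\zeta_x)=u(1-u)(1-2u)\Delta_x\rho(x,z,z').
\]
This vanishes if $z=z'$. At three distinct sites, $(\Delta_x+\Delta_z+\Delta_{z'})\rho=0$.

Write $[f]$ for the average over $y\sim x$ of $\nu_u(f\Delta\zeta_x)$, divided by $u(1-u)(1-2u)$. The definitions and the last identity give
\[
[a_{xy}\zeta_y]=\alpha_1,\quad[a_{xy}^2]=\frac{m-1}m\alpha_1,\quad[a_{xy}a_{yx}]=\alpha_2,\quad[a_{yx}\zeta_y]=-\frac{\alpha_1}2,\quad[a_{yx}^2]=0.
\]
The last two formulas use the symmetry among two, respectively three, neighbors of $y$. Hence $[s_{xy}(s_{xy}+ma_{yx}-D\zeta_y)]=D\alpha_2/2-(m^2+1)\alpha_1/(4m)$, and (b) follows.
\end{proof}

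For $H:\Z^d\to\mathbb R$, let $\nabla H$ and $\nabla^2H$ be its first and second differences along $\cN$. Put
\[
\|H\|_*=N^{-2}\|H\|_\infty+N^{-1}\|\nabla H\|_\infty+(\log N)^{-1}\|\nabla^2H\|_\infty,\qquad\Psi^0_x=\tfrac12(\zeta_x+P\zeta_x).
\]

\begin{lemma}\label{approx}
One can choose $\eps(\eta)$ and uniformly bounded local functions $\Psi_x$ with the following properties. We have $\EE|\Psi_x-\Psi_x^0|=O(\eta)$, and each transition changes $(\Psi_x)$ by $O(1)$ in $\ell^1$. If $R'<R$, then for all $H$ supported in $[-R'N,R'N]^d$,
\begin{equation}\label{weak}
\Big|\sum_x\big(H_x\cL\Psi_x-\Psi_x\Delta H_x-N^{-2}H_xq_x\big)\Big|\le\|H\|_*\,\mathcal R.
\end{equation}
Here $\mathcal R$ is a function of the configuration that does not depend on $H$, and $\EE\mathcal R=o(N^d)$ uniformly in time and in the initial configuration.
\end{lemma}

\begin{proof}
Take $\eps=\kappa\eta^2$, where $\kappa\ge\eta$ tends to zero slowly and $N$ is an even integer. Since $N^{-1}=\sqrt\kappa\,\eta^2$, errors whose mean size per site is
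\begin{equation}\label{err}
O(\eps^2+\eps\eta^3)\|H\|_\infty+O(\eps)\|\nabla H\|_\infty+O(\eta)\|\nabla^2H\|_\infty
\end{equation}
can be included in $\mathcal R$. A term $\sum H_x\cL f_x$ or $\sum(H_y-H_x)\cL f_{xy}$ with $f$ local can be removed by changing $\Psi$. We then say that it is absorbed.

Start from $\Psi_x=(2D)^{-1}\sum_{y\sim x}(1+\tilde\psi_{xy})$. By \eqref{main} and \eqref{JW}, up to errors \eqref{err}, the sum $\sum_xH_x\cL\Psi_x$ equals
\begin{equation}\label{two}
\frac1{2D}\sum_x\sum_{y\sim x}(H_y-H_x)T_{xy}+\frac{\eps(2+\eta)}{D^2}\sum_xH_x\cA\zeta_x\sum_{y\sim x}w_{xy}.
\end{equation}

\emph{The second sum.} We have
\[
w_{xy}=1+\frac{1+\eta(D\zeta_y-ma_{yx})}{m(1+\eta s_{xy})}.
\]
The coefficient of $\eta^2$ is $s_{xy}(s_{xy}+ma_{yx}-D\zeta_y)/m$, which produces $N^{-2}\sum H_xq_x$. The terms of lower order in $\sum_yw_{xy}$ have the form $c+\eta\sum_{z\ne x}c(z-x)\zeta_z$, with an even kernel $c(\cdot)$. Since $\cA(\zeta_x\zeta_z)=\zeta_z\cA\zeta_x+\zeta_x\cA\zeta_z$, they contribute $\eps\sum H_x\cA F_x$ for bounded local $F_x$, up to $O(\eps)\|\nabla H\|_\infty$ per site. By Lemma \ref{elim}(b) this is absorbed, with an error $\eps O_1\|H\|_\infty$.

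\emph{The first sum.} We have $T_{xy}=\eps^{-1}\delta_1D\omega_x(P\zeta_x-\zeta_y)+O_1$. By Lemma \ref{elim}(a) and \eqref{ell}, after absorbing a term we may replace $T_{xy}$ by $\delta_1(1-\ell_x)(P\zeta_x-\zeta_y)$. The part without $\ell_x$ gives exactly $\delta_1\sum_x\Psi_x^0\Delta H_x$. Up to errors \eqref{err}, the rest is
\[
\frac{\delta_1}{2D}\sum_x\sum_{e\in\cN}(H_{x+e}-H_x)\,\zeta_{x+e}\,\Delta\zeta_x\,(\eta-\eta^2P\zeta_x).
\]

Consider the term with $\eta$. The products $\zeta_x\zeta_{x+e}$ cancel by antisymmetry. The products $\zeta_{x+e}\zeta_{x+e'}$ are unchanged by the involution $(x,e,e')\mapsto(x+e+e',-e,-e')$, which reverses the difference of $H$ up to a second difference. So this term is of the form \eqref{err}.

In the term with $\eta^2$, pair $e$ with $-e$. Up to errors \eqref{err}, the difference $H_{x+e}-H_x$ is then multiplied by a constant of size $\eta^2$ and by the translate to $x$ of
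\[
f_e=(\zeta_e-\zeta_{-e})\,\Delta\zeta_0\,P\zeta_0.
\]
Reflection through the origin gives $\nu_u(f_e)=0$ for all $u$. By Lemma \ref{voter}(a), $\|e^{T\cA_0}f_e\|_\infty\to0$, so $f_e$ lies in the closure of the range of $\cA_0$. Local functions are a core for $\cA_0$ \cite[Chapter I]{L}. Hence there is a local $F_e$ with $\|\cA_0F_e-f_e\|_\infty\le\kappa$. By Lemma \ref{elim}(b) this term is absorbed, with an error $\eta^2(C\kappa+C_\kappa\eta)\|\nabla H\|_\infty$. If $\kappa\to0$ slowly enough, the error is of the form \eqref{err}.

The last change of $\Psi$ has size $C_\kappa\eta^2$ and a range that depends only on $\kappa$. The others have fixed range and size $O(\eps+V_1)$. This gives the stated properties of $\Psi$. It also lets us replace $\delta_1\Psi^0$ by $\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fluid}]
Apply \eqref{weak} to $H_x=H(x/N)$, with $H$ smooth and compactly supported in $(-R,R)^d$. By Lemma \ref{vac}(a), transitions occur at mean rate $O(1)$ per site. So the martingale part of $N^{-d}\sum H_x\Psi_x$ has variance $O(N^{2-d})$ up to time $N^2t$. This gives tightness and continuity of the limits. It remains to identify the limit of
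\begin{equation}\label{react}
N^{-d-2}\int_0^{N^2t}\sum_xH_xq_x(r)\,dr.
\end{equation}

\emph{One-block estimate.} Fix $T$ and a finite box around a site $x$ in the support of $H$. By Lemma \ref{vac}(a), with probability $1-O(\eps)$ the box has no vacancy at times $r$ and $r+T$, and never two at once in between. Deaths have rate $1+O(\eta)$, and a lone vacancy copies each neighbor with probability $1/D+O(\eta)$. We can therefore couple the labels with a voter model. Enlarging the box gives
\[
\EE\big|\EE[q_x(r+T)\mid\mathcal F_r]-e^{T\cA_0}q_x(\zeta(r))\big|\to0
\]
uniformly in $x$ and $r$. The differences $q_x(r+T)-\EE[q_x(r+T)\mid\mathcal F_r]$ are uncorrelated at time lags greater than $T$. So by Lemma \ref{voter} we may replace $q_x$ in \eqref{react} by $\bar q(p_T*\Psi_x)$, where $\bar q(u)=Qu(1-u)(1-2u)$. The error vanishes in $L^1$ as $\eta\to0$ and then $T\to\infty$.

\emph{Two-block estimate.} Let $\vartheta_x=\vartheta(x/N)$ be a smooth cutoff, supported in the open box and equal to one near the support of $H$. For $\gamma\in(0,1)$ put $G=\int_T^{\gamma^2N^2}p_r\,dr$. The usual heat kernel bounds give
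\[
\|G\|_1\le\gamma^2N^2,\quad\|\nabla G\|_1\le C\gamma N,\quad\|\nabla^2G\|_1\le C\log N,\quad\|G\|_\infty\le CT^{1-d/2}.
\]
Write $Y=\vartheta\Psi$ and apply Dynkin's formula to $\sum_xY_x(G*Y)_x$, which is $O(\gamma^2N^{d+2})$. Its drift is $\sum_xH'_x\cL\Psi_x$ with $H'=2\vartheta\,(G*Y)$, plus a quadratic jump term of mean $O(N^d\|G\|_\infty)$. We have $\|H'\|_*=O(1)$ and
\[
\Delta H'=2\vartheta\,\big((p_{\gamma^2N^2}-p_T)*Y\big)+O(\gamma).
\]
Since \eqref{weak} holds for all test functions at once, it applies to $H'$. We obtain
\[
N^{-d-2}\,\EE\int_0^{N^2t}\sum_xY_x\big((p_T-p_{\gamma^2N^2})*Y\big)_x\,dr\le C(\gamma+T^{1-d/2})+o(1).
\]
The Fourier transform of $p_T-p_{\gamma^2N^2}$ takes values in $[0,1]$. So the inner sum dominates $\|(p_T-p_{\gamma^2N^2})*Y\|_2^2$.

Thus $q_x$ may be replaced in \eqref{react} by $\bar q(p_{\gamma^2N^2}*Y_x)$, with an error that vanishes as $\eta\to0$ and then $\gamma\to0$. Along a convergent subsequence, the argument of $\bar q$ tends to a Gaussian mollification of $\vartheta u$. Letting $\gamma\to0$ gives \eqref{pde}.
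\end{proof}

\subsection{Coexistence}

\begin{theorem}\label{coex}
Let $d\ge3$ and $Q>0$. Then the types coexist for all $(\beta_1,\beta_2,\delta_1,\delta_2)$ in a nonempty open subset of $(0,\infty)^4$. The condition $Q>0$ holds for the nearest-neighbor model in all sufficiently high dimensions, and for some $\cN$ in every dimension $d\ge3$.
\end{theorem}

\begin{proof}
\emph{Spreading in \eqref{pde}.} Take a large centered ball in coordinates in which $\mathcal D$ is the Laplacian. Let $\varphi$ be its principal Dirichlet eigenfunction, with maximum $\varphi(0)=1$. If the ball is large enough, the eigenvalue is at most $Q/8$ and $\varphi\ge3/4$ on $[-2,2]^d$. Choose $R$ so that $(-R/2,R/2)^d$ contains the closed ball.

Let $u$ be a limit as in Theorem \ref{fluid} with $\int_{[0,1]^d}u(0)\ge1/8$. It is smooth for $t>0$, and $e^{Qt}u$ is a nonnegative supersolution of the heat equation. Hence $u(1)\ge c_0$ on the ball, with $c_0>0$ independent of $u$. Since $\bar q(v)\ge3Qv/8$ for $v\in[0,1/4]$, the function $\min\{c_0e^{Q(t-1)/4},1/4\}\varphi$ is a subsolution for $t\ge1$. So there is a $t_0$, independent of $u$, such that $u(t_0)\ge3/16$ on $[-2,2]^d$. The same holds for $1-u$.

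\emph{Block construction.} Call $j\in\Z$ good for type $i$ if that type occupies at least one eighth of the cube $N(je_1+[0,1)^d)$. Suppose that $0$ is good for type $i$. Give the other type all vacant sites and all sites outside $(-RN,RN)^d$, and freeze the latter. By monotonicity this only harms type $i$. By Theorem \ref{fluid} and Lemma \ref{vac}(a), both $-1$ and $1$ are good for type $i$ at time $t_0N^2$ with probability tending to one as $\eta\to0$, uniformly in the configuration. These events use only the marks in a box, and their range of dependence, measured in blocks, does not depend on $\eta$.

We apply the comparison with oriented percolation \cite[Section 4]{D95}. It says that if this probability exceeds a constant $p_*<1$, which depends only on the range, and all $j$ are good initially, then $0$ is good with probability at least $19/20$ at each time $2kt_0N^2$. Fix $\eta$ so that the probability exceeds $p_*$ for both types. For each of the finitely many starting configurations in the box it is continuous in the four rates. So it still exceeds $p_*$ on an open set of rates.

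For such rates, start with types that alternate with the parity of $x_1$, choosing one of the two arrangements at random. At each time $2kt_0N^2$ both types are present in the central cube with probability at least $9/10$. With a fixed positive probability nobody in that cube dies during the next $2t_0N^2$ time units. A Ces\`aro limit of the laws of $\xi_t$ is therefore translation invariant, stationary, and gives positive probability to the presence of both types. An absent type stays absent, so conditioning on this event preserves stationarity. By translation invariance each type then occupies infinitely many sites.

\emph{The sign of $Q$.} Consider the nearest-neighbor model as $d\to\infty$. The transition function $r_t$ of the rate one walk on $\Z$ satisfies $r_t(k)\le\min\{1,t\}^{|k|}(1+ct)^{-1/2}$. Bounding a hitting probability by the Green function, we get for $|z|_1\ge j$ and $j\le3$
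\begin{equation}\label{green}
\rho(0,z)\le d\int_0^\infty t^j(1+ct)^{-d/2}dt=O(D^{-j}).
\end{equation}

In the definition of $\alpha_2$ we have $|z-z'|_1=3$, except for a fraction $O(1/D)$ of the paths, and always $|x-z'|_1=2$. Since $\Delta_x\rho\ge-\rho$, it follows that $\alpha_2\ge-O(D^{-3})$.

Now let $z,z'$ be distinct neighbors of $x$. With probability $2/(3D)$, the first jump takes one of them to $x$. Hence $\rho(x,z,z')\ge2/(3D^2)$. If $x'$ is a third neighbor of $x$, then $\rho(x',z,z')=O(D^{-2})O(D^{-1})$, by \eqref{green} and the Markov property at the first coalescence. The two choices $x'\in\{z,z'\}$ give $O(D^{-2})$ and have weight $1/D$ each. Thus $\alpha_1\le-2/(3D^2)+O(D^{-3})$, and \eqref{Q} gives $Q>0$ for large $d$.

Finally, let $d\ge3$ be arbitrary, and take $d'>d$ such that $Q>0$ on $\Z^{d'}$. Add the vectors $\pm L^je_1$, $1\le j\le d'-d$, to the nearest neighbors in $\Z^d$. As $L\to\infty$, the resulting graph agrees with $\Z^{d'}$ on larger and larger balls, and $\sup_xp_t(x)\le Ct^{-3/2}$ uniformly in $L$. So the coalescence probabilities converge, and $Q>0$ for large $L$.
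\end{proof}

\section{Competitive exclusion}\label{sec4}

We return to general $d$, $\delta_1$, $\delta_2$ and $b$.

\subsection{A criterion for winning}
Let $\mathcal I$ be the space of local functions $f(\zeta,\omega)$ with $|f|\le C\chi_W$ for some $W$ and $C$. It is preserved by $\cL$ and contains $\cL\zeta_0$. An \emph{interface state} is a limit
\[
\av f=\lim\frac1{I(T)}\int_0^T\EE f(t)\,dt,\qquad f\in\mathcal I,
\]
along a sequence of times and translation invariant initial laws without vacancies for which $(i(0)+i(T))/I(T)\to0$. The rates are fixed in this limit. Since $\EE\chi_W(t)\le C_Wi(t)$, every such sequence has a convergent subsequence. An interface state is positive and translation invariant. By Dynkin's formula and Lemma \ref{vac}(b),
\begin{equation}\label{state}
\sum_{y\sim0}\av{\mathbf 1_{\{\zeta_0\ne\zeta_y\}}}=1,\qquad\av{\cL f}=0\ \ (f\in\mathcal I),\qquad\av{|O_k|}=O(\eps^{k-1/2}).
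\end{equation}

\begin{lemma}\label{crit}
If $\av{\cL\zeta_0}>0$ for every interface state, then type $1$ wins. If $\av{\cL\zeta_0}<0$ for every interface state, then type $2$ wins.
\end{lemma}

\begin{proof}
We prove the first statement, allowing constants to depend on all the rates. There are $c,C>0$ such that
\begin{equation}\label{gain}
\EE\zeta_0(T)-\EE\zeta_0(0)\ge cI(T)-C(i(0)+i(T))
\end{equation}
for all $T$ and all translation invariant initial laws without vacancies. Otherwise, take counterexamples with $c=1/j$ and $C=j$. The left side is at least $-I(T)\max\beta_i$, so $(i(0)+i(T))/I(T)\to0$. A subsequence then gives an interface state with $\av{\cL\zeta_0}\le0$.

By ergodic decomposition, it suffices to start from an ergodic law in which type $1$ is present. At time one, cubes of side $L$ filled with type $1$ have positive density. Put type $2$ on every site outside their union, and restart the clock. By monotonicity it suffices to treat this new ergodic initial law. It satisfies $i(0)\le C'\EE\zeta_0(0)/L$. So for large $L$ we have $\EE\zeta_0(0)>Ci(0)$.

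By \eqref{gain}, $I(\infty)<\infty$. The mean rate at which a label flips is at most $i(t)\max\beta_i$, so every label is eventually constant. The limiting labels agree, and $i(T)\to0$. By \eqref{gain} again, their common value is $1$ with positive probability. By ergodicity it is $1$ almost surely. Lemma \ref{vac}(a) shows that type $1$ keeps a positive density.
\end{proof}

\subsection{The error in the ratio rule}

\begin{theorem}\label{excl}
\begin{itemize}
\item[(a)] For all $\cN,\delta_1,\delta_2$ there is a constant $C$ such that type $1$ wins whenever $\lambda_1\ge\lambda_2+C$.
\item[(b)] Let $d\ge2$. There are $c,M_0>0$, depending only on $\cN$, with the following property. If $M=\delta_1/\delta_2\ge M_0$ and $\lambda_2$ is large enough in terms of $M$ and $\cN$, then type $2$ wins whenever $\lambda_1\le\lambda_2+cM$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{excl}(a)]
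The function $\tilde\psi_{0y}+\eps\beta_2-\eps(\beta_1+\beta_2)\zeta_0$ belongs to $\mathcal I$. Sum \eqref{main} over the edges at $0$. The terms $T$ cancel by translation invariance, and \eqref{state} gives
\begin{equation}\label{drift}
\frac{D(\beta_1+\beta_2)}{\delta_1\delta_2}\av{\cL\zeta_0}=b+(\delta_1+\delta_2)\sum_{y\sim0}\av{J_{0y}}+O(\eps^{1/2}).
\end{equation}
We have $|J_{0y}|\le C\chi_W$, with $C$ independent of $b$ and $\eps$. Hence there are $b_0,\lambda_0>0$ such that the right side is positive for $b=b_0$ and $\lambda_2\ge\lambda_0$. Lemma \ref{crit} and monotonicity give the claim with $C=b_0+\lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{excl}(b)]
Scale time so that $\delta_2=1$ and $\delta_1=M\ge1$. In this proof $c'$ and $C$ depend only on $\cN$, while $o(1)$ refers to $\eps\to0$ with $M$ and $b$ fixed, uniformly over interface states. By Lemma \ref{elim}(b), $\av{\cA F}=o(1)$ for every $F\in\mathcal I$ that depends only on the labels.

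Let $U_x$ be the indicator that $x$ has label $1$ and all its neighbors have label $0$. For an edge $\{x,y\}$, let $U_{xy}$ be the indicator that $x$ and $y$ have label $1$ and all their other neighbors have label $0$. Under $\cA$, a site with a disagreeing neighbor flips at rate at least $1/D$. The rate is $M$ if $U_x=1$, and at most $D$ otherwise.

The event $U_0=1$ can be entered only by a flip of the last neighbor of $0$ with label $1$. Thus $\cA U_0\le-MU_0+C\chi_W$, and
\begin{equation}\label{single}
\av{U_0}\le C/M+o(1).
\end{equation}

Fix an edge $\{x,y\}$. For a nonempty finite set $Z$ disjoint from it, let $F_Z$ be the indicator that $\zeta_x=\zeta_y=1$ and $\zeta=0$ on $Z$. Suppose that $Z'$ is obtained by adding a neighbor of $Z$ other than $x$ and $y$. Then
\[
\cA F_{Z'}\ge D^{-1}(F_Z-F_{Z'})-D(|Z'|+2)F_{Z'},
\]
so $\av{F_Z}\le C|Z'|\av{F_{Z'}}+o(1)$.

Since $d\ge2$, the graph stays connected when $x$ and $y$ are deleted. Indeed, it has one end, and every vertex has four disjoint rays. So any single site can be extended in finitely many such steps to a set containing all other neighbors of $x$ and $y$. It follows that $\av{F_{\{z\}}}\le C\av{U_{xy}}+o(1)$ for $z\sim x$, $z\ne y$. On every disagreeing edge, the endpoint with label $1$ either has $U=1$ or has a neighbor with label $1$. By \eqref{state} and \eqref{single}, for large $M$,
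\begin{equation}\label{pair}
\sum_{y\sim0}\av{U_{0y}}\ge c'+o(1).
\end{equation}

If $\zeta_y=1$ then $g_{xy}\le0$. If $\zeta_y=0$ then $g_{xy}\le\chi_W/M$. Also $h_x\le1$ unless $U_x=1$, in which case $h_x=M/D$. If $U_{xy}=1$, then $g_{xy}=-1$ and $h_x\ge1/D$. Altogether
\[
h_xg_{xy}\le\chi_W/M+U_x-U_{xy}/D.
\]
By \eqref{single} and \eqref{pair}, $\sum_y\av{J_{0y}}\le-c'/D+o(1)$ for large $M$. With $b=c'M/(2D)$, the right side of \eqref{drift} is negative for small $\eps$. Apply Lemma \ref{crit} and monotonicity.
\end{proof}

\section{The one-dimensional nearest-neighbor case}\label{sec5}

\begin{theorem}\label{oned}
Let $\cN=\{-1,1\}$. Fix $\delta_1,\delta_2$ and $s\in\mathbb R$, put $\lambda_1=\lambda_2-s\lambda_2^{-3}$, and let $K$ be as in \eqref{K}. For all sufficiently large $\lambda_2$, type $1$ wins if $s<K$, and type $2$ wins if $s>K$.
\end{theorem}

\begin{remark}
If $\delta_1>\delta_2$, every $s\in(0,K)$ gives a counterexample to the ratio rule. The advantage is opposite to that in Theorem \ref{excl}(b). The isolated pairs behind that result cannot be created by a single interface on $\Z$.
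\end{remark}

\subsection{The contact process next to a wall}
Let $\nu$ be the upper invariant law of the one-type contact process on $\{1,2,\dots\}$, with birth rate $1$ and death rate $\eps$. Let $k$ be the number of vacancies before the first individual. The \emph{shape} $X\subset\{1,2,\dots\}$ is the set of distances from that individual to the vacancies beyond it. Let $n$ be the largest integer with $\{1,\dots,n\}\subset X$. Write $\gamma$ for the law of $k$, and $\mu$ for the law of $X$ given $k=0$.

The functions used below are local in the following sense: for every $j$ they agree with a bounded local function unless some fixed window has $j$ vacancies. We replace them by such local versions with $j$ large. By Lemma \ref{vac}, this changes all identities by $O(\eps^6)$. Part (a) of that lemma applies to $\nu$, because its proof needs arrows in only one direction.

\begin{lemma}\label{wall}
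On local functions, $\nu-\gamma\otimes\mu=\eps^4\theta+O(\eps^5)$ for a linear functional $\theta$. Its only nonzero values on the events that specify a pair $(n,k)$ with $n\ge1$ are
\[
\theta(1,1)=-\tfrac1{24},\qquad\theta(2,1)=\tfrac1{16},\qquad\theta(1,2)=-\tfrac1{16}.
\]
\end{lemma}

\begin{proof}
Let $v(A)$ be the probability that $A$ is vacant, so that $v(A)=O(\eps^{|A|})$. Let $\partial A$ be the set of adjacent pairs $(x,y)$ with $x\in A$, $y\notin A$ and $y\ge1$. Stationarity gives
\[
(|\partial A|+\eps|A|)\,v(A)=\eps\sum_{x\in A}v(A\setminus x)+\sum_{(x,y)\in\partial A}v(A\cup y).
\]
By induction, $v(A)$ has an asymptotic expansion $\sum_{r\ge0}c_r(A)\eps^{|A|+r}$. Here $v(\emptyset)=1$, $c_{-1}=0$ and
\[
|\partial A|\,c_r(A)=\sum_{x\in A}c_r(A\setminus x)-|A|c_{r-1}(A)+\sum_{(x,y)\in\partial A}c_{r-1}(A\cup y).
\]
The recursion shows that $c_0$ is multiplicative over the maximal intervals of $A$. For intervals of length $1,2,3,4$ that start at $1$, it equals $1,\frac32,\frac52,\frac{35}8$. For other intervals of length $1,2,3$, it equals $\frac12,\frac12,\frac58$. Writing sets as strings, we obtain successively
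\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccccccc}
A&1&2&j&12&23&34&13&1j'&24&123&124&134\\\hline
c_1&\frac12&\frac34&\frac14&\frac34&\frac{25}{16}&\frac38&\frac74&\frac12&\frac{11}{16}&\frac{15}{16}&\frac{49}{16}&\frac72
\end{array}
\]
where $j\ge3$ and $j'\ge4$. Next,
\[
c_2(1)=\tfrac14,\qquad c_2(2)=\tfrac{25}{32},\qquad c_2(3)=\tfrac{27}{32},\qquad c_2(13)=\tfrac{95}{96}.
\]

Let $E(k,A)$ be the value of $\nu-\gamma\otimes\mu$ on the event that the gap is $k$ and $A\subset X$. It vanishes if $k=0$ or $A=\emptyset$. By multiplicativity of $c_0$ it is $O(\eps^{k+|A|+1})$. Stationarity at site $1$ gives $\gamma(1)=\eps\gamma(0)$. Therefore
\[
E(1,\{j\})=v(\{1,j+2\})-v(\{1,2,j+2\})-\eps\big[v(\{j+1\})-v(\{1,j+1\})\big].
\]
Its coefficient of $\eps^3$ is $\frac74-\frac52-\frac34+\frac32=0$ for $j=1$, and $\frac12-\frac34-\frac14+\frac12=0$ for $j\ge2$. This proves the first claim.

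The coefficients of $\eps^4$ in $E(1,\{1\})$ and $E(1,\{1,2\})$ are, respectively,
\[
\tfrac{95}{96}-\tfrac{15}{16}-\tfrac{25}{32}+\tfrac34=\tfrac1{48},\qquad\tfrac72-\tfrac{35}8-\tfrac{25}{16}+\tfrac52=\tfrac1{16}.
\]
Finally, $\mu(1\in X)=\eps/2-\eps^2/4+O(\eps^3)$, so up to $O(\eps^5)$,
\[
E(2,\{1\})=\big(\tfrac34\eps^3-\tfrac{21}{16}\eps^4\big)-\big(\tfrac32\eps^2-\tfrac74\eps^3\big)\big(\tfrac12\eps-\tfrac14\eps^2\big)=-\tfrac1{16}\eps^4.
\]
Taking differences in $n$ gives the stated values.
\end{proof}

\subsection{The velocity of the interface}

\begin{proof}[Proof of Theorem \ref{oned}]
Fix an interface state. On $\Z$, a flip changes the number of disagreeing edges by $0$ or $-2$. By \eqref{state}, flips of the second kind have total rate zero. Stationarity also shows that a finite pattern of positive mass passes positive mass to every pattern with nonconstant labels that it can reach.

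Restrict the state to $\{\zeta_0\ne\zeta_1\}$ and normalize it to a probability law. By Lemma \ref{vac}(b), there are a.s.\ infinitely many individuals on each side. From such a configuration with two disagreeing edges, finitely many deaths and births lead to a flip of the second kind. Hence there is a.s.\ only one disagreeing edge. Reflect the configuration if necessary, so that type $1$ is on the left. We obtain a stationary law $\pi$ for the process seen from the interface, and $\av{\cL\zeta_0}$ has the sign of the mean velocity of that interface.

Let $r_1$ be the position of the rightmost $1$, let $r_2$ be that of the leftmost $2$, and put $k=r_2-r_1-1$. Let $X_i$ be the shape of type $i$ seen from $r_i$, and $n_i$ the length of its initial run of vacancies. Divide all rates by $\beta_1+\beta_2$. The generator becomes
\[
L=pL_1+(1-p)L_2,\qquad p=\beta_1/(\beta_1+\beta_2),
\]
where $L_i$ moves type $i$ with birth rate $1$ and death rate $1/\lambda_i$. Note that $1/\lambda_1=\eps+s\eps^5+O(\eps^9)$.

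The point $(1-p)r_1+pr_2$ differs from the position of the interface by a local function, so it has the same mean velocity. Births cancel in its drift. The velocity is therefore
\begin{equation}\label{vel}
p(1-p)\big[\eps\,\pi(n_2-n_1)-s\eps^5\big]+O(\eps^6).
\end{equation}

Under $L_i$, the pair $(k,X_i)$ evolves as the contact process next to a wall, and the other shape stays fixed. Let $\pi_0=\mu\otimes\gamma\otimes\mu$ be the product law of $(X_1,k,X_2)$. Lemma \ref{wall} gives $\pi_0(L_iF)=O(\eps^4)$ for local $F$.

Write $L=L^0+\eps L'+O(\eps^5)$, where $L^0=pL_1^0+(1-p)L_2^0$ contains the births. Let $f$ be local and vanish when there are no vacancies. Under $L^0$ the vacancies are filled, and $F=\int_0^\infty e^{tL^0}f\,dt$ is local with $L^0F=-f$. Since $\pi(LF)=0$,
\begin{equation}\label{iter}
(\pi-\pi_0)(f)=\pi_0(LF)+\eps(\pi-\pi_0)(L'F)+O(\eps^5).
\end{equation}
Iterating shows that $\pi-\pi_0=O(\eps^4)$ on local functions. So the middle term on the right is $O(\eps^5)$.

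Take $f=pn_1$. Then $F=F(n_1,k)$ and $F(0,k)=0$. For $n\ge1$, a birth at the far end of the initial run lowers $n$ by one. A birth from $r_1$, into that run or into the gap, resets $n$ to zero. Thus
\[
L^0_1F(n,k)=F(n-1,k)-(2+\mathbf 1_{\{k\ge1\}})F(n,k).
\]
Also $L_2^0$ lowers a positive $k$ by one at rate one. Put $z=(1-p)/(1+2p)$, which is $z_1+O(\eps^4)$. The equation $L^0F=-f$ gives $F(1,0)=\frac12$, $F(2,0)=\frac54$ and
\[
F(n,k)=\tfrac{1-z}3\big(n+F(n-1,k)\big)+zF(n,k-1),\qquad k\ge1.
\]
The values of $-L_1^0F$ at $(1,1)$, $(2,1)$ and $(1,2)$ are therefore
\[
1+\frac z2,\qquad2+\frac{17z}{12}-\frac{z^2}6,\qquad1+\frac{z^2}2.
\]

Given $X_1$, the $\pi_0$-mean of $L_2F$ is $O(\eps^4)$. It vanishes unless $n_1\ge1$, which has probability $O(\eps)$. So $\pi_0(L_2F)=O(\eps^5)$. By Lemma \ref{wall}, $\pi_0(L_1F)=-\eps^4\theta(L_1^0F)+O(\eps^5)$. Substituting in \eqref{iter}, and arguing in the same way for type $2$, we find
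\[
\pi(n_i)=\mu(n)+\frac{4+13z_i-8z_i^2}{192}\,\eps^4+O(\eps^5),\qquad i=1,2.
\]
Hence $\pi(n_2-n_1)=K\eps^4+O(\eps^5)$. The velocity \eqref{vel} equals $p(1-p)(K-s)\eps^5+O(\eps^6)$, uniformly over interface states. Lemma \ref{crit} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CD} B. Chan and R. Durrett. A new coexistence result for competing contact processes. \emph{Ann. Appl. Probab.} 16, 2006.

\bibitem{CDL} B. Chan, R. Durrett and N. Lanchier. Coexistence for a multitype contact process with seasons. \emph{Ann. Appl. Probab.} 19, 2009.

\bibitem{CDP} J. T. Cox, R. Durrett and E. A. Perkins. Voter model perturbations and reaction diffusion equations. \emph{Ast\'erisque} 349, 2013.

\bibitem{OD} M. M. de Oliveira and R. Dickman. The advantage of being slow: the quasi-neutral contact process. \emph{PLoS ONE} 12, 2017.

\bibitem{D84} R. Durrett. Oriented percolation in two dimensions. \emph{Ann. Probab.} 12, 1984.

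\bibitem{D95} R. Durrett. Ten lectures on particle systems. In \emph{Lectures on Probability Theory (Saint-Flour, 1993)}, Lecture Notes in Math. 1608. Springer, 1995.

\bibitem{D09} R. Durrett. Coexistence in stochastic spatial models. \emph{Ann. Appl. Probab.} 19, 2009.

\bibitem{DN94} R. Durrett and C. Neuhauser. Particle systems and reaction-diffusion equations. \emph{Ann. Probab.} 22, 1994.

\bibitem{DN97} R. Durrett and C. Neuhauser. Coexistence results for some competition models. \emph{Ann. Appl. Probab.} 7, 1997.

\bibitem{GY} O. G\"un and A. Yilmaz. Fluid limit for the Poisson encounter-mating model. arXiv:1411.7220.

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} 118, 1988.

\bibitem{Ku} T. G. Kurtz. A limit theorem for perturbed operator semigroups with applications to random evolutions. \emph{J. Funct. Anal.} 12, 1973.

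\bibitem{L} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{LKD} Y. T. Lin, H. Kim and C. R. Doering. Features of fast living: on the weak selection for longevity in degenerate birth-death processes. \emph{J. Stat. Phys.} 148, 2012.

\bibitem{MPV} T. Mountford, P. L. Barrios Pantoja and D. Valesin. The asymmetric multitype contact process. \emph{Stochastic Process. Appl.} 129, 2019.

\bibitem{NNS} S. Nanda, C. M. Newman and D. L. Stein. Dynamics of Ising spin systems at zero temperature. \emph{Amer. Math. Soc. Transl. Ser. 2} 198, 2000.

\bibitem{N} C. Neuhauser. Ergodic theorems for the multitype contact process. \emph{Probab. Theory Related Fields} 91, 1992.

\bibitem{OHLN} H. Ohtsuki, C. Hauert, E. Lieberman and M. A. Nowak. A simple rule for the evolution of cooperation on graphs and social networks. \emph{Nature} 441, 2006.

\end{thebibliography}

\end{document}
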